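\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{On entropic matroids that are not multilinear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 1998, J.~Simonis and A.~Ashikhmin asked whether the matroid of every almost
affine code has a multilinear representation. In terms of secret sharing, the
question is whether every access structure with an ideal scheme also has an
ideal multilinear scheme.

We show that the answer is negative. We construct a connected matroid on $615$
elements that is entropic but cannot be represented, even approximately, by
subspaces over any field or division ring. Its ports have ideal perfect secret
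sharing schemes, while the information ratio of their multilinear schemes is
bounded away from~$1$. The matroid is glued from small perturbations of the Fano
and non-Fano configurations. The two parts still require different
characteristics, but they can be represented on a common alphabet.
\end{abstract}

\section{Introduction}

Consider random variables $X_e$, $e\in E$, with values in an alphabet of $q\ge2$
symbols. Suppose that the entropy of each subfamily $X_S$ is an integer multiple
of $\log q$. Then
$$
\rk(S)=H(X_S)/\log q
$$
is the rank function of a matroid. We call this matroid \emph{entropic of order
$q$}. The projection of the support of the distribution to any $S$ has exactly
$q^{\rk(S)}$ elements, i.e., the support is an \emph{almost affine
code}~\cite{sa}. The same matroids are known as partition
representable~\cite{matus99} and as secret-sharing matroids~\cite{seymour}. By a
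theorem of Brickell and Davenport~\cite{bd}, they describe the access structures
that have \emph{ideal} schemes, where no share is longer than the secret.

The standard examples come from linear algebra. A matroid is \emph{multilinear}
if there are an integer $d\ge1$ and subspaces $V_e$ of a vector space such that
$\dim\sum_{e\in S}V_e=d\cdot\rk(S)$ for all $S$. Multilinear matroids over fields
are entropic. Simonis and Ashikhmin~\cite{sa} showed that this class contains
the non-Pappus matroid, and they asked about the converse:
\begin{center}
\emph{Is every entropic matroid multilinear?}
\end{center}
The problem is discussed, e.g., in~\cite{bbpt,bbfp,ky}, and to our knowledge it
has remained open. Non-linear almost affine codes are plentiful (any Latin square
is one), but the question concerns their matroids.

Several weaker separations are known. Combining two characteristics gives
network codes~\cite{dfz05} and secret sharing schemes~\cite{bw,jk} that
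outperform linear ones, but these schemes are not ideal. For the larger class of
\emph{almost entropic} matroids, defined by limits of entropy profiles, the
direct sum of the Fano and non-Fano matroids is an example that is not
multilinear; see~\cite{bbfp,khazaei} for the neighbouring classes. However,
Mat\'u\v{s}~\cite{matus99} proved that this sum is not entropic. The order of the
Fano matroid must be a power of two, and the order of the non-Fano matroid must
be odd.

Our approach resembles an idea of Kaced and Romashchenko~\cite{kr}. They showed
that some consequences of exact constraints on entropies are \emph{essentially
conditional}: they do not follow from any unconditional inequality, and this is
revealed by a small perturbation of the constraints. A similar distinction separates
the two obstructions associated with the Fano and non-Fano matroids. The
restriction on the characteristic of a field follows from unconditional rank
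inequalities~\cite{bkl,dfz15}, so it survives a perturbation. The restriction on
the size of an alphabet is derived from exact independences, and we show that a
suitable perturbation destroys it.

More precisely, we define two matroids $M_7$ and $M_6$ and prove the following.
\begin{itemize}
\item $M_7$ is multilinear only in characteristic $2$, and $M_6$ only in other
characteristics.
\item Nevertheless, $M_7$ and $M_6$ are entropic of the same order.
\end{itemize}
Gluing them along one element, we get a connected entropic matroid that is not
multilinear. We also get an ideal access structure for which multilinear schemes
cannot even approach the ideal share size.

The main work is to produce exact codes, since approximate ones are not enough
here. We perturb uniform distributions while keeping prescribed marginals, and we
join distributions by conditional independence, as in~\cite{zy97,kr}. We also
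adapt two ideas from design theory. The first is to combine a signed integer
solution with a positive fractional one~\cite{gj,rs}. The second is the block
spreading of Wilson~\cite{wilson} and Blanchard~\cite{blanchard}, which reduces
the index of a design by means of a finite field. The new difficulty is that the
codes on several overlapping flats must be modified together, at a cost that does
not depend on the size of the alphabet.

Our alphabets are very large, and we do not try to optimize the parameters. The
method does not tell whether an entropic matroid can violate Ingleton's
inequality, or whether the dual of an entropic matroid must be entropic.

In Section~\ref{sec-matroids} we define the two matroids and study their linear
representations. In Section~\ref{sec-designs} we construct codes with bounded
multiplicities, and in Section~\ref{sec-elimination} we remove the
multiplicities. Section~\ref{sec-main} contains the main theorem and its
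application to secret sharing.

\section{Two matroids that require different characteristics}
\label{sec-matroids}

Denote the seven non-zero vectors of $\{0,1\}^3$ by their supports:
$1,2,3,12,13,23,123$. Over any field, they form the collinear triples
\begin{gather*}
\{1,2,12\},\quad\{1,3,13\},\quad\{2,3,23\},\\
\{1,23,123\},\quad\{2,13,123\},\quad\{3,12,123\}.
\end{gather*}
In characteristic $2$ there is a seventh triple, $\{12,13,23\}$. We treat the
two configurations together and denote the number of triples by $k\in\{6,7\}$. A
characteristic is \emph{suitable} if it is $2$ for $k=7$, or different from $2$
for $k=6$.

We fix the numbers
$$
n=44,\qquad r=2n-1=87,\qquad R=3n-14=118.
$$
Replace each point $i$ by a group $E_i$ of $n$ elements, and let $E$ be the union
of the seven groups. A \emph{line} is the union of the three groups of a
collinear triple. Thus there are $k$ lines, each has $3n$ elements, and two lines
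share $n$ elements. For $t\in\{R,R+1\}$ and $S\subseteq E$ put
\begin{equation}\label{eq-rank}
\rk_t(S)=\min\big\{\,|S|,\ t,\ r+\min_L|S\setminus L|\,\big\},
\end{equation}
where $L$ ranges over the lines. The matroid $M_k$ is defined by the rank
function $\rk_R$. So a group, a line and the whole set have ranks $n$, $2n-1$ and
$3n-14$, instead of the unperturbed values $n$, $2n$ and $3n$.

We have to check that (\ref{eq-rank}) defines a matroid. We use Rado's
theorem~\cite{rado} in the following form, see~\cite{lovasz}. If
$W_1,\ldots,W_s$ are subspaces of a finite-dimensional space over an infinite
field, then the rank of generic vectors $w_j\in W_j$ is
$$
\min_{J\subseteq\{1,\ldots,s\}}\Big(\dim\sum_{j\in J}W_j+s-|J|\Big).
$$
As usual, ``generic'' refers to all tuples in a non-empty Zariski-open set.

Let $\Phi$ be an infinite field of suitable characteristic, and let
$U=\Phi^3\otimes\Phi^n$. For a point $i$ put $U_i=i\otimes\Phi^n$. For a line $L$
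let $U_L$ be the sum of its three spaces $U_i$, so $\dim U_L=2n$. Choose generic
vectors $v_e\in U_i$ for $e\in E_i$, together with finitely many generic vectors
in the spaces $U_L$ and $U$. Then any $s$ of these vectors have rank
\begin{equation}\label{eq-rado}
\min\big\{\,s,\ 3n,\ 2n+\min_L s_L\,\big\},
\end{equation}
where $s_L$ counts those among them that were chosen in a space not contained in
$U_L$. Indeed, every sum in Rado's formula corresponds to a flat of the
configuration. The empty flat, the whole plane and the collinear triples give the
three terms of~(\ref{eq-rado}). A point contains at most $n$ of the vectors, and
a two-point flat at most $2n$, so these flats give values at least $s$.

\begin{proposition}\label{prop-linear}
For $t\in\{R,R+1\}$, the function $\rk_t$ is the rank function of a family of
vectors over any infinite field of suitable characteristic.
\end{proposition}
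\begin{proof}
Take one auxiliary generic vector in each $U_L$, and $3n-t-k$ more in $U$. These
$3n-t$ vectors are independent. By~(\ref{eq-rado}), together with the vectors
$v_e$, $e\in S$, they have rank
$$
\min\big\{\,|S|+3n-t,\ 3n,\ 2n+\min_L|S\setminus L|+3n-t-1\,\big\}=\rk_t(S)+3n-t.
$$
It remains to pass to the quotient by their span.
\end{proof}

Now we show that the perturbation is too small to affect the restriction on the
characteristic. The argument is the usual one for the Fano and non-Fano
configurations, with an account of the lost dimensions
(cf.~\cite{bkl,dfz15}).

\begin{theorem}\label{th-characteristic}
There is a constant $\delta>0$ with the following property. Let $V_e$, $e\in E$,
be subspaces of a finite-dimensional space over a division ring, and assume that
for some $d>0$
$$
\Big|\,\frac1d\dim\sum_{e\in S}V_e-\rk_R(S)\Big|\le\delta
\quad\mbox{for all }S\subseteq E.
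$$
Then the characteristic of the division ring is suitable.
\end{theorem}
\begin{proof}
We measure dimensions in units of $d$; the constants in $O(\delta)$ are absolute.
Let $V_i=\sum_{e\in E_i}V_e$. Up to $O(\delta)$, each $V_i$ has dimension $n$.
Two or three spaces of a collinear triple span dimension $2n-1$, so two of them
meet in dimension $1$. A non-collinear triple spans dimension $R$, and so does
the whole family. In particular, the kernel of the summation map on
$V_1\oplus V_2\oplus V_3$ has dimension $14+O(\delta)$.

Up to codimension $O(\delta)$, we have $V_{123}\subseteq V_1+V_{23}$ and
$V_{23}\subseteq V_2+V_3$. Hence, on a subspace of $V_{123}$ of codimension
$O(\delta)$ there is a linear map
$$
g\mapsto(g_1,g_2,g_3)\in V_1\oplus V_2\oplus V_3,
\qquad g=g_1+g_2+g_3,
$$
such that $g_2+g_3\in V_{23}$. By symmetry, there are two more such maps, one with
$g_1+g_3\in V_{13}$ and one with $g_1+g_2\in V_{12}$. The difference of any two
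of the maps takes values in the kernel mentioned above. Therefore, all three
agree on a subspace $G$ with
$$
\dim G\ge n-2\cdot14-O(\delta)=16-O(\delta).
$$

Suppose that $k=7$ and the characteristic is not $2$. For $g\in G$,
$$
2g_1=(g_1+g_2)+(g_1+g_3)-(g_2+g_3).
$$
So $g_1$ lies in $V_1\cap(V_{12}+V_{13}+V_{23})$, which has dimension
$n+r-R+O(\delta)=13+O(\delta)$. If $g_1=0$, then $g\in V_{123}\cap V_{23}$. Thus
$\dim G\le14+O(\delta)$.

Suppose that $k=6$ and the characteristic is $2$. For $g\in G$, the triple
$(g_1+g_2,\,g_1+g_3,\,g_2+g_3)$ lies in the kernel of the summation map on
$V_{12}\oplus V_{13}\oplus V_{23}$. This kernel has dimension $14+O(\delta)$. If
the triple is zero, then $g\in V_{123}\cap V_1$. Thus $\dim G\le15+O(\delta)$.

In both cases we have a contradiction when $\delta$ is small enough.
\end{proof}

\section{Codes with bounded multiplicities}\label{sec-designs}

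We first allow a basis to determine a codeword only up to a fixed number of
possibilities. We say that a map is \emph{$\lambda$-to-one} if every element of
its target set has exactly $\lambda$ preimages.

By a \emph{test} we mean a subset of $E$ of one of the following two kinds:
\begin{itemize}
\item $L\cup S$, where $L$ is a line, $S\subseteq E\setminus L$ and $|S|=R-r$;
\item a set $B$ of size $R$ with $|B\cap L|<r$ for every line $L$.
\end{itemize}
If a test $\tau$ does not contain a line $L$, then
\begin{equation}\label{eq-overlap}
|\tau\cap L|\le r-1\qquad\mbox{and}\qquad|\tau\setminus L|\ge R-r+1.
\end{equation}
For the second kind this is immediate. For the first kind it follows from
$n+R-r=75<r$ and $2n>R-r$. Thus no test contains two lines. This is the feature
that distinguishes $M_k$ from the unperturbed configurations, in which one basis
can span several lines independently.

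A \emph{design} for $M_k$ consists of an alphabet $Q$, a finite set $Y$ of
\emph{blocks}, and a finite set $Y_L$ of \emph{$L$-blocks} for each line $L$.
Each $L$-block carries a word in $Q^L$. Each block $z$ carries a word in $Q^E$
and, for each $L$, an $L$-block $z^L$ whose word is the restriction of the word
of $z$. Different blocks or $L$-blocks may carry the same word. The design has
\emph{order} $|Q|$ and \emph{indices} $(\lambda,\mu)$ if the natural maps satisfy
the following conditions:
\begin{itemize}
\item[(D1)] $Y_L\to Q^I$ is $\lambda$-to-one for all $L$ and all $I\subset L$
with $|I|=r$;
\item[(D2)] $Y\to Y_L\times Q^S$ is $\mu$-to-one for every test $L\cup S$ of the
first kind;
\item[(D3)] $Y\to Q^B$ is $\lambda\mu$-to-one for every test $B$ of the second
kind.
\end{itemize}

\begin{proposition}\label{prop-exact}
If $M_k$ has a design of order $q\ge2$ and indices $(1,1)$, then $M_k$ is
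entropic of order $q$.
\end{proposition}
\begin{proof}
Let $X$ be the word of a uniformly random block. A basis of $M_k$ either is a
test of the second kind, or consists of $r$ elements of a line and $R-r$ elements
outside it. In both cases the restriction of $X$ to the basis is uniform. Hence
$H(X_S)\ge\rk_R(S)\log q$ for all $S$. On the other hand, $|Y|=q^R$ and
$|Y_L|=q^r$. So $X_S$ takes at most $q^{|S|}$, at most $q^R$, and at most
$q^{r+|S\setminus L|}$ values, which gives the opposite inequality.
\end{proof}

For $M_6$ we can get designs of every order by adding bounded noise to a linear
code over the integers.

\begin{proposition}\label{prop-integers}
There are $\lambda$ and $\mu$ such that $M_6$ has a design of indices
$(\lambda,\mu)$ and order $q$ for every $q\ge1$.
\end{proposition}
\begin{proof}
Proposition~\ref{prop-linear}, applied over $\mathbb{Q}$, gives linear forms
$v_e:\Z^R\to\Z$ that represent $M_6$. Let $N_L$ be the common kernel of the forms
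$v_e$, $e\in L$. It is a direct summand of rank $R-r$, and $P_L=\Z^R/N_L$ is free
of rank $r$. For $I$, $S$, $B$ as in (D1)--(D3), the forms define maps
$$
P_L\to\Z^I,\qquad N_L\to\Z^S,\qquad\Z^R\to\Z^B.
$$
Each is an injection between free abelian groups of equal rank. Choose $c\ge1$
such that the image of each of them contains $c$ times its target, and let
$C=\{0,\ldots,c-1\}$.

Let $v:P\to\Z^J$ be any of these maps. We claim that the map
$$
P/qP\times C^J\to(\Z/q)^J,\qquad(x,\nu)\mapsto v(x)+\nu
$$
is $c^{|J|}$-to-one. Indeed, the distribution of $v(x)$ for a uniform $x$ is
invariant under adding $c$ to any coordinate. So the distribution of $v(x)+\nu$
is invariant under adding $1$ to any coordinate, and hence it is uniform.

Now take $Q=\Z/q$, $Y=(\Z/q)^R\times C^E$ and $Y_L=P_L/qP_L\times C^L$. A pair
$(x,\nu)$ carries the symbols $v_e(x)+\nu_e$, and $Y\to Y_L$ is the natural
projection. For a given $L$-block, $x$ ranges over a coset of $N_L/qN_L$. Thus
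the claim gives (D1)--(D3) with $\lambda=c^{3n}$ and $\mu=c^{4n}$.
\end{proof}

These indices are even, and we will be able to eliminate only powers of a
suitable prime. So our next goal is to change the indices. We need a standard
inclusion--exclusion formula. A \emph{marginal} of a function on a product of
finite sets is obtained by summation over the omitted coordinates.

\begin{lemma}\label{lem-marginals}
Consider a product of finite sets with a fixed base point, and a non-empty family
$\mathcal{A}$ of sets of coordinates. For each $\sigma\in\mathcal{A}$ let
$g_\sigma$ be an integer-valued function of the coordinates in $\sigma$. Assume
that any two of these functions have the same marginal on their common
coordinates. For a non-empty $\mathcal{S}\subseteq\mathcal{A}$, take the common
marginal of the $g_\sigma$, $\sigma\in\mathcal{S}$, on $\bigcap\mathcal{S}$. Extend
it to a function $g^{\mathcal{S}}$ on the whole product by placing all its mass
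at the base values of the other coordinates. Then
$$
g=\sum_{\emptyset\ne\mathcal{S}\subseteq\mathcal{A}}(-1)^{|\mathcal{S}|+1}g^{\mathcal{S}}
$$
is integer-valued and has marginal $g_\sigma$ on every $\sigma\in\mathcal{A}$.
\end{lemma}
\begin{proof}
If $\mathcal{S}$ is non-empty and does not contain $\sigma$, then
$g^{\mathcal{S}}$ and $g^{\mathcal{S}\cup\{\sigma\}}$ have the same marginal on
$\sigma$. These terms cancel, and only $\mathcal{S}=\{\sigma\}$ remains.
\end{proof}

\begin{proposition}\label{prop-indices}
Fix $k$, a prime $p$, positive integers $\lambda,\mu$, and a positive multiple
$m$ of $\lambda\mu$. There are powers $\lambda',\mu'$ of $p$ such that the
following holds for all $q$. If $M_k$ has a design of order $q$ and indices
$(\lambda,\mu)$, then it has a design of order $qm$ and indices
$(\lambda',\mu')$.
\end{proposition}
\begin{proof}
The new alphabet is $Q\times A$, where $A=\Z/m$. Each old block will be paired
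with a multiset of words over $A$. Informally, the old blocks that compete for
the same symbols must share a total weight that need not be divisible by their
number. They take the remainder in turn, according to the sum of the new symbols.

We number the preimages in (D1)--(D3). This gives maps $\chi_I:Y_L\to\Z/\lambda$,
$\chi_{L\cup S}:Y\to\Z/\mu$ and $\chi_B:Y\to\Z/\lambda\mu$, each bijective on
every fibre of the corresponding map. Square brackets below denote the indicator
of a condition.

We use the following rounding rule twice. Suppose we have finitely many pairs
$(g,f)$ of functions, each pair on a common finite set, where $g$ is
integer-valued and $f$ is positive and rational. Let $\Delta$ be a common
denominator of the values of all the functions $f$. For a positive integer $t$
with remainder $t_0$ modulo $\Delta$, put
\begin{equation}\label{eq-rounding}
w=t_0\,g+(t-t_0)f.
\end{equation}
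Then $w$ is integer-valued. For all large $t$, we have $w\ge\frac78tf>0$ for all
the pairs simultaneously.

\medskip
\emph{Step 1: the new $L$-blocks.} Fix $y\in Y_L$. We work with functions of
$(a,\kappa)\in A^L\times\Z/\mu$; the extra coordinate $\kappa$ is needed in
Step~2. Let $f$ be the constant function of total mass $m^r/\lambda$. We prescribe
the following marginals:
$$
\begin{array}{ll}
\big[\,\chi_I(y)+\sum_{e\in I}a_e\equiv0\pmod\lambda\,\big]
 &\mbox{on }a_I,\mbox{ for }I\subset L,\ |I|=r;\\[3pt]
m/(\lambda\mu)&\mbox{on }(a_J,\kappa),\mbox{ for }J\subset L,\ |J|=r-1.
\end{array}
$$
The functions in the second row are marginals of $f$. A function in the first row
becomes a marginal of $f$ after summation over any one $a_e$. So the prescribed
functions are consistent, and Lemma~\ref{lem-marginals} gives an integer-valued
$g$ with these marginals.

The function $g$ depends on $y$ only through the tuple $(\chi_I(y))_I$. The set
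of possible tuples is finite and does not depend on $q$. Hence we can choose a
power $\lambda'$ of $p$, independent of the design, that is large enough for the
rounding rule. Let $w_y(a,\kappa)$ be given by~(\ref{eq-rounding}) with
$t=\lambda'$, and let $w_y(a)=\sum_\kappa w_y(a,\kappa)$.

The new $L$-blocks are the triples $(y,a,j)$ with $1\le j\le w_y(a)$. Such a
triple carries the word of $y$ paired with $a$. We assign to it a value
$\kappa_y(a,j)\in\Z/\mu$ so that, for given $a$, each $\kappa$ occurs
$w_y(a,\kappa)$ times. This assignment is chosen by a fixed rule from the
function $w_y$.

Consider the $\lambda$ old $L$-blocks with given symbols on $I$. For each $a_I$,
exactly one of them has indicator $1$, while the marginal of $f$ is $1/\lambda$.
So their marginals at $a_I$ sum to $t_0+(\lambda'-t_0)=\lambda'$. This is (D1).
We record three more properties, valid for each $y$:
\begin{itemize}
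\item[(i)] there are $\lambda'm^r/\lambda$ pairs $(a,j)$;
\item[(ii)] for a uniformly random pair $(a,j)$ and any $J\subset L$ of size
$r-1$, the tuple $(a_J,\kappa_y(a,j))$ is uniformly distributed;
\item[(iii)] the density $d_y(a)$ of this random $a$ with respect to the uniform
distribution on $A^L$ is at least $7/8$.
\end{itemize}

\medskip
\emph{Step 2: the new blocks.} Fix $z\in Y$. A \emph{labelled word} consists of
$a\in A^E$ and, for each line $L$, a label $j_L$ with
$1\le j_L\le w_{z^L}(a_L)$. The \emph{coordinates of a test} $\tau$ are the
symbols $a_e$, $e\in\tau$, together with $j_L$ if $\tau$ contains $L$.

We define a distribution on labelled words. First choose $a$ with density
$$
1+\sum_L\big(d_{z^L}(a_L)-1\big)
$$
with respect to the uniform distribution. By (iii), this density is at least
$1/8$. Then choose the labels uniformly and independently given $a$. By (ii)
and~(\ref{eq-overlap}), the term of a line $L$ contributes nothing to the
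marginal on a test that does not contain $L$. Hence the marginal on a test $B$ is
uniform. On a test $L\cup S$ the density of the symbols is $d_{z^L}(a_L)$, so the
triple $(a_L,j_L,a_S)$ is uniform on its admissible values.

Let $f$ be this distribution multiplied by $\lambda'm^R/(\lambda\mu)$. It is
positive and rational. By (i), its marginal is the constant $1/\mu$ on the
coordinates of a test $L\cup S$, and the constant $\lambda'/(\lambda\mu)$ on a
test $B$. Now we prescribe the integer marginals
$$
\begin{array}{rcl}
g_{L\cup S}&=&\big[\,\chi_{L\cup S}(z)+\kappa_{z^L}(a_L,j_L)+\sum_{e\in S}a_e
\equiv0\pmod\mu\,\big],\\[3pt]
g_B&=&\lambda'\cdot\big[\,\chi_B(z)+\sum_{e\in B}a_e\equiv0\pmod{\lambda\mu}\,\big].
\end{array}
$$
To check consistency, we show that $g_\tau$ and $f$ have the same marginal on the
coordinates that $\tau$ shares with any other test $\tau'$.

If $\tau=B$, then $\tau'$ omits some $e\in B$ by~(\ref{eq-overlap}), and summation
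over $a_e$ suffices. The same holds if $\tau=L\cup S$ and $\tau'=L\cup S'$, with
$e\in S\setminus S'$. In the remaining case $\tau=L\cup S$, and $\tau'$ does not
contain $L$. By~(\ref{eq-overlap}), the shared coordinates are among $(a_J,a_S)$
for some $J\subset L$ of size $r-1$. By (ii), the indicator has average $1/\mu$
for fixed $(a_J,a_S)$, as required.

Apply Lemma~\ref{lem-marginals}, letting the labels range over a sufficiently
large interval of integers with base value $1$, and extending the $g_\tau$ by
zero. The resulting function $g$ is supported on labelled words. Indeed, in a
term $g^{\mathcal{S}}$ either $j_L=1$, or all the tests in $\mathcal{S}$ contain
$L$, in which case the term vanishes for $j_L>w_{z^L}(a_L)$.

The pair $(g,f)$ depends on $z$ only through the values $\chi_\tau(z)$ and
$\chi_I(z^L)$. So again a large power $\mu'$ of $p$ can be chosen independently
of the design. Let $w_z$ be given by~(\ref{eq-rounding}) with $t=\mu'$. For each
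labelled word $(a,(j_L)_L)$ we create $w_z(a,(j_L)_L)$ new blocks. They carry the
word of $z$ paired with $a$, and the $L$-blocks $(z^L,a_L,j_L)$.

In an old fibre of (D2) there are $\mu$ blocks, and for given $(a_L,j_L,a_S)$
exactly one of them has indicator $1$. Thus the new fibre has
$t_0+(\mu'-t_0)=\mu'$ elements. In the same way, a new fibre of (D3) has
$t_0\lambda'+(\mu'-t_0)\lambda'=\lambda'\mu'$ elements.
\end{proof}

\section{Elimination of multiplicities}\label{sec-elimination}

Now we pair the blocks with words over a finite field of characteristic $p$.
Each block gets only a part of a shifted linear code, and the shifts are chosen
so that competing blocks get complementary parts. The following lemma is a
version of the spreading trick of~\cite{wilson,blanchard}.

Let $W$ be a finite-dimensional space over a field of characteristic $p$, and let
$h_1,\ldots,h_s\in W$. We say that a pair $(u,\ell)$ of linear forms on $W$
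\emph{separates} these vectors if all $u(h_i)$ are non-zero and the ratios
$\ell(h_i)/u(h_i)$ are linearly independent over the prime field $\F_p$.

Over the algebraic closure $\overline{\F}_p$, a generic pair separates any given
non-zero and pairwise non-proportional vectors. Indeed, there are finitely many
non-zero tuples $(\varepsilon_i)\in\F_p^s$. For each of them, the sum
$\sum_i\varepsilon_i\,\ell(h_i)/u(h_i)$ is a non-zero rational function of
$(u,\ell)$, since it has a pole along the hyperplane $u(h_i)=0$ whenever
$\varepsilon_i\ne0$.

\begin{lemma}\label{lem-spreading}
Let $W$ be a finite-dimensional space over a finite field $K$ of characteristic
$p$, and let $\Tr:K\to\F_p$ be the trace. Assume that $(u,\ell)$ separates
$h_1,\ldots,h_s$. Let $\varphi_i:Y\to Z_i$ be $m_i$-to-one maps of finite sets,
where $p$ divides every $m_i$. Then there are elements $c_y\in K$, $y\in Y$, such
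that for
$$
Y'=\{(y,x)\in Y\times W:\ u(x)=c_y,\ \Tr\,\ell(x)=0\}
$$
each map
$$
Y'\to Z_i\times(W/Kh_i),\qquad(y,x)\mapsto(\varphi_i(y),\,x+Kh_i)
$$
is $(m_i/p)$-to-one.
\end{lemma}
\begin{proof}
Choose functions $\psi_i:Y\to\F_p$ that take all values equally often on every
fibre of $\varphi_i$. The trace form is non-degenerate, so by the independence of
the ratios we can find $c_y\in K$ with
$$
\Tr\big(c_y\,\ell(h_i)/u(h_i)\big)=\psi_i(y)\quad\mbox{for all }i.
$$
Fix $i$ and a coset of $Kh_i$. Let $x_0$ be the unique point of this coset with
$u(x_0)=0$. Its unique point with $u(x)=c_y$ is $x=x_0+c_yh_i/u(h_i)$. This point
satisfies $\Tr\,\ell(x)=0$ if and only if $\psi_i(y)=-\Tr\,\ell(x_0)$. The last
equality holds for exactly $m_i/p$ elements $y$ in each fibre of $\varphi_i$.
\end{proof}

\begin{proposition}\label{prop-elimination}
Let $p$ be a suitable prime, and let $\lambda,\mu$ be powers of $p$. There is an
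integer $D\ge0$ such that the following holds for all $q$. If $M_k$ has a design
of order $q$ and indices $(\lambda,\mu)$, then it has a design of order $qp^D$
and indices $(1,1)$.
\end{proposition}
\begin{proof}
We describe two operations. Each multiplies the order by the size of a finite
field of characteristic $p$ that depends only on $k$ and $p$. The first divides
$\lambda$ by $p$ and multiplies $\mu$ by a fixed power of $p$. The second divides
$\mu$ by $p$ and keeps $\lambda$. It is enough to repeat the first operation
until $\lambda=1$, and then the second until $\mu=1$.

\medskip
\emph{The first operation.} Assume that $p$ divides $\lambda$. Over
$\overline{\F}_p$, take generic vectors $v_e$ as in Section~\ref{sec-matroids},
and two generic vectors $u_L,\ell_L\in U_L$ for each line. We regard the vectors
of $U$ and $U_L$ as linear forms on the dual spaces $U^*$ and $U_L^*$.

By~(\ref{eq-rado}), any $r+1=2n$ of the vectors $v_e$, $e\in L$, form a basis of
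$U_L$. So for $I\subset L$ of size $r$, the common kernel of the $v_e$, $e\in I$,
in $U_L^*$ is spanned by one vector $h_I$. Different sets $I$ give
non-proportional vectors. Keeping the $v_e$ fixed, we may therefore assume in
addition that each pair $(u_L,\ell_L)$ separates the vectors $h_I$, $I\subset L$.
Let $K$ be a finite field that contains all the coordinates involved. From now on
the spaces are taken over $K$.

For each $L$, apply Lemma~\ref{lem-spreading} to $W=U_L^*$ and the maps in (D1).
The new $L$-blocks are
$$
Y_L'=\{(y,x)\in Y_L\times U_L^*:\ u_L(x)=c_y,\ \Tr\,\ell_L(x)=0\}.
$$
Such a pair carries the word of $y$ paired with $(v_e(x))_{e\in L}$. The forms
$v_e$ identify $U_L^*/Kh_I$ with $K^I$, so (D1) holds with index $\lambda/p$. The
new blocks are all the pairs $(z,x)\in Y\times U^*$ such that
$(z^L,x|_{U_L})\in Y_L'$ for every $L$. Such a pair carries these $L$-blocks, and
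the word of $z$ paired with $(v_e(x))_{e\in E}$.

Put $\nu=|K|^{3n-R-2k}(|K|/p)^k$. This is a power of $p$ and an integer, since
$R+2k\le3n$.

For a test $B$ of the second kind, consider the $R+2k$ vectors $v_e$ ($e\in B$)
and $u_L,\ell_L$ (all $L$). At most $(r-1)+2=2n$ of them were chosen inside any
one $U_L$, so they are independent by~(\ref{eq-rado}). Given $z$ and the values
$v_e(x)$, $e\in B$, there are therefore exactly $\nu$ choices for $x$. Thus the
map in (D3) is $\lambda\mu\nu$-to-one.

For a test $L\cup S$, a new $L$-block prescribes $x$ on $U_L$. As a basis of
$U_L$ we take $u_L$ and $r$ of the vectors $v_e$, $e\in L$. Add to it the vectors
$v_e$ ($e\in S$) and $u_{L'},\ell_{L'}$ ($L'\ne L$). By (\ref{eq-overlap})
and~(\ref{eq-rado}), these $R+2k-1$ vectors are independent. So for each of the
$\mu$ possible old blocks there are
$$
|K|^{3n-R-2k+1}(|K|/p)^{k-1}=\nu p
$$
choices for $x$. We have obtained a design of indices $(\lambda/p,\ \mu\nu p)$.

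\medskip
\emph{The second operation.} Assume that $p$ divides $\mu$. By
Proposition~\ref{prop-linear} with $t=R+1$, there is a linear code
$W\subseteq\overline{\F}_p^{\,E}$ whose projection to each $S$ has dimension
$\rk_{R+1}(S)$. In particular, $\dim W=R+1$.

By (\ref{eq-rank}) and~(\ref{eq-overlap}), every test has rank $R$ in this code.
So the words that vanish on a test $\tau$ are the multiples of one word $h_\tau$.
The union of two distinct tests has at least $R+1$ elements. It also has at least
$R-r+1$ elements outside any line $L$: this follows from~(\ref{eq-overlap})
unless the tests are $L\cup S$ and $L\cup S'$, and then it follows from $S\ne S'$.
Hence the union has rank $R+1$, and the words $h_\tau$ are pairwise
non-proportional. Choose a pair $(u,\ell)$ that separates them, and pass to a
finite field $K$ over which all these objects are defined.

Write $W|_L$ for the projection of $W$ to $L$. It has dimension $r$ and projects
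bijectively to any $r$ coordinates. We take $Y_L\times W|_L$ as the set of new
$L$-blocks, so (D1) holds with the same $\lambda$. Apply
Lemma~\ref{lem-spreading} to $W$ and to all the maps in (D2) and (D3). The set
$Y'$ from the lemma is the set of new blocks. A pair $(z,x)$ carries the word of
$z$ paired with $x$, and the $L$-blocks $(z^L,x|_L)$. By counting dimensions,
projection gives isomorphisms
$$
W/Kh_{L\cup S}\cong W|_L\times K^S,\qquad W/Kh_B\cong K^B.
$$
So the conclusion of the lemma is exactly (D2) and (D3) for the indices
$(\lambda,\mu/p)$.
\end{proof}

\section{An entropic matroid that is not multilinear}\label{sec-main}

The Fano matroid has no order with an odd prime factor, and the non-Fano matroid
has no even order~\cite{matus99}. For the perturbed matroids both restrictions
disappear.

\begin{theorem}\label{th-orders}
(a) There is an integer $q_0\ge2$ such that $M_6$ is entropic of order $q$ for
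every positive multiple $q$ of $q_0$.

(b) For every $m\ge2$ there is an integer $D\ge0$ such that $M_7$ is entropic of
order $2^Dm$.

In particular, $M_6$ and $M_7$ are entropic of a common order.
\end{theorem}
\begin{proof}
(a) Start with the design of any order $q$ from
Proposition~\ref{prop-integers}. Apply Proposition~\ref{prop-indices} with $p=3$
and $m=\lambda\mu$, and then Proposition~\ref{prop-elimination}. We get a design
of order $qm3^D$ and indices $(1,1)$, where $m$ and $D$ do not depend on $q$. By
Proposition~\ref{prop-exact}, we can take $q_0=2m3^D$.

(b) Start with the trivial design of order $1$ and indices $(1,1)$, in which all
sets are singletons. Apply Proposition~\ref{prop-indices} with $p=2$ and the
given $m$, and then Propositions~\ref{prop-elimination} and~\ref{prop-exact}.

For the last claim, use (b) with $m=q_0$.
\end{proof}

\begin{theorem}\label{th-main}
There is a connected entropic matroid $M$ on $615$ elements that is not
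multilinear over any field or division ring. Moreover, there is $\delta>0$ such
that no family of subspaces has its dimension function, after any rescaling,
within $\delta$ of the rank function of $M$ on all subsets.
\end{theorem}
\begin{proof}
Take random variables $(X_e)_{e\in E}$ and $(X_e)_{e\in E'}$ that represent $M_6$
and $M_7$ with the same order $q$. Rename the elements so that
$E\cap E'=\{e_0\}$. In both distributions $X_{e_0}$ is uniform on $q$ symbols. So
we can join them, making the two families independent given $X_{e_0}$.

Let $S\subseteq E$ and $S'\subseteq E'\setminus\{e_0\}$. If $S$ spans $e_0$ in
$M_6$, then
$$
H(X_{S\cup S'})=H(X_S)+H(X_{S'}|X_{e_0}).
$$
Otherwise $X_S$ is independent of $X_{e_0}$, hence of the whole second family,
and $H(X_{S\cup S'})=H(X_S)+H(X_{S'})$. In both cases we have an integer multiple
of $\log q$. Thus the joint distribution defines an entropic matroid $M$ (the
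parallel connection of $M_6$ and $M_7$) on $2\cdot7n-1=615$ elements.

The restriction of $M_k$ to a line is the uniform matroid of rank $r$ on $3n$
elements, which is connected. The lines pairwise intersect and cover the ground
set, so $M_6$ and $M_7$ are connected. They share an element, so $M$ is connected
too.

Finally, let $\delta$ be as in Theorem~\ref{th-characteristic}. A family of
subspaces that approximates $M$ within $\delta$ approximates both $M_6$ and
$M_7$. Then the characteristic must be both equal to $2$ and different from $2$,
which is impossible.
\end{proof}

In a perfect secret sharing scheme, each set of participants either determines
the secret or has shares independent of it. The sets of the first type are
\emph{qualified} and form the \emph{access structure}. The \emph{information
ratio} is the largest entropy of a share divided by the entropy of the secret. A
scheme is \emph{multilinear} if the secret and the shares are linear images of a
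uniformly random vector over a finite field.

We use the polymatroid form of the Brickell--Davenport theorem~\cite{bd,mp},
together with Lehman's theorem that a connected matroid is determined by any of
its ports~\cite{lehman}. They give the following statement. Let $M$ be a
connected matroid with a distinguished element $e_0$, and let $h$ be a
polymatroid on the same set, with $h(e_0)=1$ and $h(e)\le1$ for all $e$. Assume
that for each $S$ not containing $e_0$, the difference $h(S\cup\{e_0\})-h(S)$ is
$0$ if $S$ spans $e_0$ in $M$, and $1$ otherwise. Then $h$ is the rank function
of $M$.

\begin{theorem}\label{th-sharing}
There are an access structure $\Gamma$ on $614$ participants and a constant
$\varepsilon>0$ such that $\Gamma$ has an ideal perfect scheme, while every
multilinear scheme for $\Gamma$, over any finite field and with a secret of any
length, has information ratio at least $1+\varepsilon$.
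\end{theorem}
\begin{proof}
Let $e_0$ be any element of the matroid $M$ from Theorem~\ref{th-main}, and let
$\Gamma$ consist of the sets of other elements that span $e_0$. In an entropic
representation of $M$, take $X_{e_0}$ as the secret and the other variables as
the shares. Each value $H(X_{e_0}|X_S)$ is $0$ or $\log q$, so this is an ideal
perfect scheme for $\Gamma$.

Suppose that no suitable $\varepsilon$ exists. Then there is a sequence of
multilinear schemes for $\Gamma$ whose information ratios have upper limit at
most $1$. Divide their entropy profiles by the entropy of the secret. We get a
bounded sequence of rescaled dimension functions of families of subspaces. Any of
its limit points is a polymatroid $h$ that satisfies the assumptions stated
above. Hence $h$ is the rank function of $M$, which contradicts
Theorem~\ref{th-main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbfp} M.~Bamiloshin, A.~Ben-Efraim, O.~Farr\`as, C.~Padr\'o.
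Common information, matroid representability, and secret sharing schemes.
\emph{Des. Codes Cryptogr.} 89 (2021).

\bibitem{bbpt} A.~Beimel, A.~Ben-Efraim, C.~Padr\'o, I.~Tyomkin.
Multi-linear secret-sharing schemes. \emph{Proc. TCC} 2014.

\bibitem{bw} A.~Beimel, E.~Weinreb.
Separating the power of monotone span programs over different fields.
\emph{SIAM J. Comput.} 34 (2005).

\bibitem{blanchard} J.~L.~Blanchard.
A construction for orthogonal arrays with strength $t\ge3$.
\emph{Discrete Math.} 137 (1995).

\bibitem{bkl} A.~Blasiak, R.~Kleinberg, E.~Lubetzky.
Lexicographic products and the power of non-linear network coding.
\emph{Proc. FOCS} 2011; arXiv:1108.2489.

\bibitem{bd} E.~F.~Brickell, D.~M.~Davenport.
On the classification of ideal secret sharing schemes.
\emph{J. Cryptology} 4 (1991).

\bibitem{dfz05} R.~Dougherty, C.~Freiling, K.~Zeger.
Insufficiency of linear coding in network information flow.
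\emph{IEEE Trans. Inform. Theory} 51 (2005).

\bibitem{dfz15} R.~Dougherty, C.~Freiling, K.~Zeger.
Characteristic-dependent linear rank inequalities with applications to network
coding. \emph{IEEE Trans. Inform. Theory} 61 (2015).

\bibitem{gj} J.~E.~Graver, W.~B.~Jurkat.
The module structure of integral designs.
\emph{J. Combin. Theory Ser.~A} 15 (1973).

\bibitem{jk} A.~Jafari, S.~Khazaei.
On abelian and homomorphic secret sharing schemes.
\emph{J. Cryptology} 34 (2021).

\bibitem{kr} T.~Kaced, A.~Romashchenko.
On essentially conditional information inequalities.
\emph{Proc. IEEE ISIT} 2011; arXiv:1103.2545.

\bibitem{khazaei} S.~Khazaei.
Folded-algebraic matroids: characteristic rigidity and almost-entropic
separation. arXiv:2609.01664 (2026).

\bibitem{ky} L.~K\"uhne, G.~Yashfe.
On entropic and almost multilinear representability of matroids.
arXiv:2206.03465.

\bibitem{lehman} A.~Lehman.
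A solution of the Shannon switching game.
\emph{J. Soc. Indust. Appl. Math.} 12 (1964).

\bibitem{lovasz} L.~Lov\'asz.
Flats in matroids and geometric graphs.
In \emph{Combinatorial Surveys}, Academic Press, 1977.

\bibitem{mp} J.~Mart\'{\i}-Farr\'e, C.~Padr\'o.
On secret sharing schemes, matroids and polymatroids.
\emph{J. Math. Cryptol.} 4 (2010).

\bibitem{matus99} F.~Mat\'u\v{s}.
Matroid representations by partitions. \emph{Discrete Math.} 203 (1999).

\bibitem{rado} R.~Rado.
A theorem on independence relations. \emph{Quart. J. Math. Oxford} 13 (1942).

\bibitem{rs} D.~K.~Ray-Chaudhuri, N.~M.~Singhi.
On existence and number of orthogonal arrays.
\emph{J. Combin. Theory Ser.~A} 47 (1988).

\bibitem{seymour} P.~D.~Seymour.
On secret-sharing matroids. \emph{J. Combin. Theory Ser.~B} 56 (1992).

\bibitem{sa} J.~Simonis, A.~Ashikhmin.
Almost affine codes. \emph{Des. Codes Cryptogr.} 14 (1998).

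\bibitem{wilson} R.~M.~Wilson.
Constructions and uses of pairwise balanced designs.
\emph{Math. Centre Tracts} 55 (1974).

\bibitem{zy97} Z.~Zhang, R.~W.~Yeung.
A non-Shannon-type conditional inequality of information quantities.
\emph{IEEE Trans. Inform. Theory} 43 (1997).

\end{thebibliography}

\end{document}
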